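\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Nm}{{\rm Nm}}

\begin{document}
\title[Weil classes for CM-fields of degree $4$, $6$, and $8$]
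{Hodge generic abelian varieties with algebraic Weil classes for CM-fields of degree four, six, and eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\QQ(\cos(2\pi/N))$ have degree $f\leq 4$, and let $K$ be a totally complex quadratic extension of $F$. If $f$ is even, $K$ is arbitrary. If $f$ is odd, we impose a condition at one prime. We prove that every moduli space of abelian $4f$-folds of split Weil type for $K$ contains a dense union of Hodge generic subvarieties of dimension $5-f$, along which the Weil classes are algebraic. The Hodge conjecture holds for all powers of a very general member of each of these subvarieties. The result applies to every quartic CM-field containing $\sqrt2$, $\sqrt3$, or $\sqrt5$, whether or not it is Galois over $\QQ$.

The cycles come from a genus $5$ curve $B$ on an abelian surface, with the property that a nodal curve pulls back to an even divisor under the addition map of $B\times B$. Cyclic covers of $B$ yield a five-dimensional family of abelian varieties whose Hodge group is a form of ${\rm Spin}(7)$ over $F$, and whose invariant $4$-forms are algebraic. The fields $K$ appear along the Noether--Lefschetz loci of this family.
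\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{An outline of the construction}
Let $K$ be a CM-field, let $F$ be its maximal totally real subfield, and set $f:=[F:\QQ]$. Consider a polarized complex abelian variety $A$ with an embedding $K\rightarrow\End_\QQ(A)$, such that the Rosati involution restricts to complex conjugation on $K$. Set $U:=H^1(A,\QQ)$ and $d:=\dim_KU$. Write $U\otimes_\QQ\CC=\oplus_\tau U_\tau$, where $\tau$ runs over the complex embeddings of $K$. One says that $A$ is of \emph{Weil type} if each $U_\tau$ has Hodge numbers $(d/2,d/2)$. In that case the subspace
\[
HW(A):=\wedge^d_KU\subset H^d(A,\QQ),\qquad HW(A)\otimes_\QQ\CC=\oplus_\tau\wedge^dU_\tau,
\]
consists of Hodge classes, called \emph{Weil classes} \cite[Sec.~4]{deligne-milne}.

We take $d=4$, the first value for which these are not divisor classes. Thus $\dim A=4f$. The polarization is the trace of a skew-hermitian form on $U$, and $A$ is \emph{split} if this form has an isotropic $K$-plane. The period domain $\Omega(U)$ is a product of $f$ copies of the symmetric domain of $SU(2,2)$ and has dimension $4f$. By a \emph{moduli space} we mean an arithmetic quotient of $\Omega(U)$. We call $A$ \emph{Hodge generic} if its Hodge group is ${\rm Res}_{F/\QQ}SU(U)$. Such an $A$ is simple with $\End_\QQ(A)=K$, and its non-zero Weil classes are not polynomials in divisor classes.

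For imaginary quadratic $K$, Markman proved that Weil classes are algebraic on all fourfolds and on split sixfolds \cite{markman-kummers,markman-sixfolds}. In \cite{markman-CM} he extended his strategy to all CM-fields. It requires semiregular secant sheaves, and their existence for $[K:\QQ]>2$ is left open there. For cyclotomic $K$, Schoen constructed Weil cycles on Prym varieties of cyclic covers \cite{schoen}; see \cite{patel-zhang} for abelian covers. The recent proof of the Hodge conjecture for CM abelian varieties \cite{openai,milne} treats every $K$, at those points of the moduli space where the Hodge group is a torus. When $K$ is not abelian over $\QQ$, we know of no earlier example with $d\geq4$ in which $A$ is Hodge generic and $HW(A)$ is algebraic.

Fix an even integer $N\geq4$. Set $\zeta:=e^{2\pi i/N}$, and from now on let $F:=\QQ(\zeta+\zeta^{-1})$. Consider the totally definite quaternion algebra over $F$
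\begin{equation}\label{eq-H}
\HH:=\QQ(\zeta)\oplus\QQ(\zeta)j,\qquad j\zeta=\zeta^{-1}j,\quad j^2=-1.
\end{equation}

\begin{thm}\label{thm-main}
Assume that $f\leq4$, and let $K$ be a totally complex quadratic extension of $F$. If $f$ is odd, assume that $K$ embeds in $\HH$ over $F$. Let $\M$ be any moduli space of polarized abelian $4f$-folds of split Weil type for $K$. Then $\M$ contains a dense countable union of irreducible locally closed subvarieties $Z$ of dimension $5-f$ with the following properties.
\begin{enumerate}
\item The Weil classes are algebraic on every member of $Z$.
\item A very general member of $Z$ is Hodge generic, and the Hodge conjecture holds for all of its powers.
\end{enumerate}
\end{thm}

The fields covered by the theorem are the following (Lemma \ref{lem-embedding}).
\[
\begin{array}{c|l|l|c}
[K:\QQ]&F&\mbox{condition on }K&\dim Z\\ \hline
2&\QQ&2\mbox{ or }3\mbox{ does not split}&4\\
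4&\QQ(\sqrt2),\ \QQ(\sqrt3),\ \QQ(\sqrt5)&\mbox{none}&3\\
6&\QQ(\cos\frac{2\pi}{n}),\ n=7,9&\mathfrak p\mbox{ does not split}&2\\
8&\QQ(\cos\frac{2\pi}{n}),\ n=15,16,20,24&\mbox{none}&1
\end{array}
\]
Here $\mathfrak p$ is the unique prime of $F$ dividing $n$. The theorem is unconditional, and its proof uses neither semiregularity nor \cite{openai}. It falls short of the full goal of \cite{markman-CM}: for $f\geq2$ we do not obtain algebraicity on the whole of $\M$, and we say nothing about $d>4$ or about other real fields.

We describe the construction, which works for every $N$. Let $(P,\Theta)$ be a principally polarized abelian surface, and let $D\in|2\Theta|$ have a node at the origin. Such pairs depend on five parameters. A point of $P$ of order $N$ determines a $\mu_N$-cover of $P$ with local monodromy $-1$ along $D$. Let $Y$ be its minimal resolution. Each faithful eigenspace of $H^2(Y,\CC)$ has Hodge numbers $(1,5,1)$. Prym theory provides a genus $5$ curve $B$ and an addition map $m:B\times B\rightarrow P$, and the main geometric point is that $m^*D$ is divisible by two. Consequently, $Y$ is dominated by the square of a $\mu_N$-cover of $B$. An isogeny factor $X$ of the Jacobian of this cover satisfies the following.

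\begin{thm}[Propositions \ref{prop-spin} and \ref{prop-cayley}, Lemma \ref{lem-Lambda}]\label{thm-spin}
For every even $N\geq4$ there is a five-dimensional family of abelian $8f$-folds $X$ with $\HH\subset\End_\QQ(X)$, such that the following holds. The Lie algebra of the generic Hodge group is $\so(\Lambda)$, for a quadratic space $\Lambda$ over $F$ of signature $(2,5)$ at every real place. The space $H^1(X,\CC)$ is a sum of eight-dimensional spin representations $V_k$. The invariant quadratic tensor of the seven-dimensional summand of $\wedge^2V_k$ is algebraic on $X^4$, for every $k$ and every member $X$.
\end{thm}

The space $\Lambda$ acts on $H^1(X,\QQ)$ by Clifford multiplication. If $\lambda\in\Lambda$ is a Hodge class, then $K=F(\lambda)$ acts on $X$. If in addition $K$ splits $\HH$, then $X$ is isogenous to $A\times A$ with $A$ of split Weil type, and the tensors of Theorem \ref{thm-spin} project onto the Weil classes of $A$. Requiring $\lambda$ to be Hodge imposes $f$ conditions on five parameters, which explains the dimension $5-f$.

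The passage from $\so(7)$-invariants to Weil classes is due, for $F=\QQ$, to van Geemen and Verra \cite{vGV}. They showed that the Hodge conjecture for a family of quaternionic eightfolds of $\so(7)$-type implies it for infinitely many families of fourfolds of Weil type, and they proposed to look for such families among Prym varieties. Theorem \ref{thm-spin} carries out this proposal over every real cyclotomic field. The idea of realizing a spin representation by dominating a surface by a product of curves goes back to Paranjape \cite{paranjape}. The curve $B$ is an instance of the polygonal constructions of Prym theory \cite{donagi}.

\subsection{Organization of the paper}
Section \ref{sec-notation} fixes notation. In Section \ref{sec-surface} we compute the monodromy of the surfaces $Y$ by studying their period map at products of elliptic curves. In Section \ref{sec-curve} we construct $B$ and the rational map to $Y$. Section \ref{sec-spin} proves Theorem \ref{thm-spin}. In Section \ref{sec-weil} we obtain Weil classes from a Hodge vector in $\Lambda$. In Section \ref{sec-NL} we show that such vectors exist along Hodge generic loci, and we prove Theorem \ref{thm-main}. Section \ref{sec-examples} contains examples.

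\section{Notation}\label{sec-notation}

\begin{center}
\begin{tabular}{lll}
$I$ & the group $(\ZZ/N\ZZ)^\times$, of order $2f$ &\\
$(P,\Theta,D)$ & an abelian surface with a nodal curve in $|2\Theta|$ & Sec.~\ref{sec-cover}\\
$\Theta_b$ & the translate of $\Theta$ by $b\in P$ &\\
$Y$ & a $\mu_N$-cover of the blow-up of $P$ at $0$ & Sec.~\ref{sec-cover}\\
$T$, $T_k$ & the faithful part of $H^2(Y,\QQ)$, its eigenspaces & Sec.~\ref{sec-cover}\\
$\phi_k$ & the derivative of the period map of $T_k$ & Sec.~\ref{sec-derivative}\\
$B$, $\tilde B$ & a genus $5$ curve and a $\mu_N$-cover of it & Sec.~\ref{sec-curve}\\
$V$, $V_k$ & the faithful part of $H^1(\tilde B,\QQ)$, its eigenspaces & Sec.~\ref{sec-domination}\\
$X$ & an abelian $8f$-fold with $H^1(X,\QQ)=V$ & Sec.~\ref{sec-domination}\\
$(\Lambda,Q)$ & a quadratic space of endomorphisms of $V$ & Sec.~\ref{sec-Lambda}
\end{tabular}
\end{center}

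\medskip
For a $\mu_N$-cover with monodromy character $\psi$, the \emph{$k$-th eigenspace} of its cohomology is the cohomology of the base with coefficients in $\psi^k$. The \emph{faithful part} is the rational subspace whose complexification is the sum of the eigenspaces with $k\in I$.

We call a complex cohomology class \emph{algebraic} if it is a $\CC$-linear combination of cycle classes. For rational classes this is the usual notion. We regard $H^1(X)^{\otimes n}$ as a K\"unneth summand of $H^n(X^n)$. Algebraic tensors are preserved by the action of $\End_\QQ(X)\otimes\CC$ on each factor.

Consider a polarizable integral variation of Hodge structure over a smooth connected quasi-projective base. Its \emph{monodromy algebra} $\fh$ is the complexified Lie algebra of the Zariski closure of the monodromy group. We use two standard facts \cite[Sec.~4]{deligne-hodge}, \cite[Theorem 1]{andre}.
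\begin{enumerate}
\item[(M1)] The algebra $\fh$ is semisimple and is an ideal in the complexified Lie algebra of the generic Hodge group. In particular, it inherits a Hodge decomposition at every point.
\item[(M2)] The derivative of the period map takes values in $\fh^{-1,1}$. Indeed, it annihilates all $\fh$-invariant tensors, by the theorem of the fixed part.
\end{enumerate}

\section{A rank seven variation from a nodal curve on an abelian surface}\label{sec-surface}

\subsection{A cyclic cover}\label{sec-cover}
Consider the universal abelian surface over the quotient of the Siegel upper half space by the principal congruence subgroup of level $8N$. It carries the symmetric theta divisor $\Theta$ of characteristic $\left[\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right]$ and the section $a=(1/N,1/N)$ of order $N$. Over a diagonal period matrix we have
\[
P=E_1\times E_2,\qquad\Theta=(E_1\times\{0\})\cup(\{0\}\times E_2).
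\]
The divisors $D\in|2\Theta|$ passing through $0$ form a $\PP^2$-bundle. Let $S_0$ be the open subset where the only singularity of $D$ is an ordinary node at $0$. It is smooth and connected of dimension $5$; explicit points are given in Proposition \ref{prop-torelli}.

Each such $D$ is irreducible. Otherwise $D=D_1+D_2$ with $D_1\cdot D_2=1$, and the even number $D_1\cdot D=D_1^2+1$ would be odd. Hence $D$ has geometric genus $4$ and topological Euler characteristic $-7$. We shrink $S_0$ so that the universal divisor is cut out by a section of $\OO(2\Theta)$. This amounts to trivializing a line bundle on $S_0$, so we may retain any given finite set of points. We retain those used in Proposition \ref{prop-torelli}.

The square root of the equation of $D$ defines a character $\epsilon:\pi_1(P\setminus D)\rightarrow\{\pm1\}$. Let $\chi:\pi_1(P)\rightarrow\mu_N$ be the character of the flat line bundle $\OO(\Theta_a-\Theta)$. It has order $N$. The product $\epsilon\chi$ surjects onto $\mu_N$ and is trivial on a loop around the exceptional curve of the blow-up of $0$. It thus defines a smooth connected $\mu_N$-cover $Y$ of this blow-up, branched along the strict transform of $D$. Let $T$ be the faithful part of $H^2(Y,\QQ)$, with eigenspaces $T_k$, $k\in I$. Set $\T:=\T_P(-\log D)$.

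\begin{lem}\label{lem-T}
Let $k\in I$. The $k$-th eigenspace of $H^i(Y,\CC)$ vanishes for $i\neq2$. The space $T_k$ has Hodge numbers $(1,5,1)$, and
\[
T_k^{2,0}=H^0(\OO_P(\Theta_{ka})),\qquad T_k^{1,1}=H^1(\T(\Theta_{ka})).
\]
\end{lem}

\begin{proof}
As $k$ is odd, $(\epsilon\chi)^k=\epsilon\chi^k$ has monodromy $-1$ around each branch of $D$. Its restriction to the twice punctured exceptional curve has no cohomology. The eigenspace is therefore
\[
H^i(P\setminus D,\epsilon\chi^k)=H^i_c(P\setminus D,\epsilon\chi^k).
\]
The surface $P\setminus D$ is affine of Euler characteristic $7$. So these groups vanish for $i\neq 2$, and $\dim T_k=7$.

The canonical extension of $\epsilon\chi^k$ is $\mathcal L_k=\OO_P(\Theta_{ka}-2\Theta)$, and
\[
T_k^{p,2-p}=H^{2-p}(\Omega^p_P(\log D)\otimes\mathcal L_k),
\]
by \cite{timmerscheidt}. Now $\Omega^2_P(\log D)\cong\OO_P(2\Theta)$ and $\Omega^1_P(\log D)\cong\T(2\Theta)$. Finally, $h^0(\OO_P(\Theta_{ka}))=h^2(\mathcal L_k)=1$.
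\end{proof}

The involution $-1$ of $P$ preserves $\epsilon$ and inverts $\chi$. It lifts to an automorphism $j_Y$ of $Y$ with $j_Y\zeta=\zeta^{-1}j_Y$. The square $j_Y^2$ lies in $\mu_N$ and commutes with $j_Y$, so it is $\pm1$. The non-degenerate form
\begin{equation}\label{eq-form}
(x,y):=\int_Yx\cup j_Y^*y
\end{equation}
on $T_k$ is thus symmetric or alternating. It is symmetric, since $\dim T_k$ is odd. A change of lift multiplies it by a root of unity, so the monodromy algebra preserves it.

\subsection{The derivative of the period map}\label{sec-derivative}
For $s\in S_0$, let
\[
\phi_k:\T_{S_0,s}\rightarrow\Hom(T_k^{2,0},T_k^{1,1})\cong\so(T_k)^{-1,1}
\]
be the derivative of the period map. Both spaces have dimension $5$.

\begin{lem}\label{lem-kernel}
Set $b:=ka$ and assume that $0\notin\Theta_b$. Then $\ker\phi_k$ is isomorphic to the kernel of the map of four-dimensional spaces
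\[
r_b:H^0(\OO_{\Theta_b}(\Theta_b))\otimes H^0(\T_P)\longrightarrow H^0(\OO_{D\cap\Theta_b}(D+\Theta_b))
\]
induced by $\T_P\rightarrow\OO_D(D)$.
\end{lem}

\begin{proof}
\underline{Step 1:} We show that the Kodaira--Spencer map $\T_{S_0,s}\rightarrow H^1(\T)$ is an isomorphism. The Jacobian ideal of a node is its maximal ideal $\mathfrak m$, so we have the exact sequence
\begin{equation}\label{eq-log}
0\rightarrow\T\rightarrow\T_P\rightarrow\mathfrak m\,\OO_D(D)\rightarrow0.
\end{equation}
It yields
\[
0\rightarrow H^0(\mathfrak m\,\OO_D(D))/H^0(\T_P)\rightarrow H^1(\T)\rightarrow H^1(\T_P).
\]
The image of the last map annihilates $c_1(D)$, so it lies in the tangent space of the Siegel space. The composition $H^0(\T_P)\rightarrow H^0(\OO_D(D))\rightarrow H^1(\OO_P)$ is an isomorphism, as $D$ is ample. The first term is hence the tangent space to the plane of divisors in $|2\Theta|$ through $0$. The Kodaira--Spencer map is compatible with these two identifications, so it is bijective.

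\underline{Step 2:} The map $\phi_k$ is cup product with the Kodaira--Spencer class. By Lemma \ref{lem-T} it is the map $H^1(\T)\rightarrow H^1(\T(\Theta_b))$ induced by the equation $\theta_b$ of $\Theta_b$. Every section of $\T_P(\Theta_b)$ is $\theta_b$ times a constant vector field, and no non-zero constant vector field is tangent to the ample curve $D$. Hence $H^0(\T(\Theta_b))=0$ and
\[
\ker\phi_k\cong H^0(\T(\Theta_b)|_{\Theta_b}).
\]
The curve $\Theta_b$ misses the node and has no component in common with $D$. So (\ref{eq-log}) remains exact on $\Theta_b$, and the last group is $\ker r_b$. The dimensions follow from $h^0(\OO_{\Theta_b}(\Theta_b))=2$ and $D\cdot\Theta=4$.
\end{proof}

\begin{prop}\label{prop-torelli}
Let $k\in I$.
\begin{enumerate}
\item The map $\phi_k$ is an isomorphism at a general point of $S_0$.
\item If $l\in I$ and $l\neq\pm k$, then there is a point of $S_0$ at which $\phi_k$ is injective and $\phi_l$ is not.
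\end{enumerate}
\end{prop}

\begin{proof}
Take $P=E_1\times E_2$, with Weierstrass functions $\wp_1$ and $\wp_2$. Let $e_i$ and $e'_{i'}$ be their finite branch values. Let $D\in|2\Theta|$ be the closure of the curve
\[
\wp_1(z_1)=c\,\wp_2(z_2)+c',\qquad c\neq0.
\]
It meets $\Theta$ only at $0$, where its tangent cone is $z_2^2=cz_1^2$. It is smooth elsewhere, provided $e_i\neq ce'_{i'}+c'$ for all $i,i'$.

Write $b=ka=(b_1,b_2)$. We have $2b_1\neq0$ and $2b_2\neq0$, since $N\geq4$. The curve $\Theta_b$ is the union of $E_1\times\{b_2\}$ and $\{b_1\}\times E_2$, and it misses $0$. The partial derivatives of $\theta_b$ form a basis $s_1,s_2$ of $H^0(\OO_{\Theta_b}(\Theta_b))$. Each $s_i$ vanishes identically on one component, and on the other it vanishes only at $b$. If $b\in D$, then every element of the image of $r_b$ vanishes at $b$. In that case $r_b$ is not surjective, so $\phi_k$ is not injective.

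Suppose instead that $b\notin D$ and that $D$ meets each component of $\Theta_b$ in two distinct points. An element of $\ker r_b$ then consists of one constant vector field for each component, which is tangent to $D$ at both points of intersection. On $E_1\times\{b_2\}$ these points are $(\pm u,b_2)$ with $2u\neq0$. The conormal vectors of $D$ there are
\[
\pm\wp_1'(u)\,dz_1-c\,\wp_2'(b_2)\,dz_2.
\]
They are linearly independent, so the vector field vanishes. The same applies to the other component. Hence $\phi_k$ is injective. The hypotheses hold for general $(c,c')$, which proves (1).

For (2), set $x_n:=\wp_1(n/N)$ and $y_n:=\wp_2(n/N)$, and take $c':=x_l-cy_l$. Then $la\in D$, so $\phi_l$ is not injective. The remaining requirements on $D$ and $ka$ are
\begin{align*}
x_l-e_i&\neq c(y_l-e'_{i'}), & x_k-x_l&\neq c(y_k-y_l),\\
x_l+c(y_k-y_l)&\neq e_i, & y_l+(x_k-x_l)/c&\neq e'_{i'}.
\end{align*}
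They hold for general $c$, because $x_l\neq e_i$, $y_l\neq e'_{i'}$, and $x_k\neq x_l$.
\end{proof}

\subsection{The monodromy algebra}
The local systems $T_k$ and $T_{-k}$ are dual. So the monodromy algebra $\fh_T$ of $T$ is contained in $\oplus_{k\in I/\pm1}\so(T_k)$.

\begin{prop}\label{prop-monodromy}
We have $\fh_T=\oplus_{k\in I/\pm1}\so(T_k)$.
\end{prop}

\begin{proof}
The image of $\fh_T$ in $\so(T_k)$ contains $\so(T_k)^{-1,1}$ at a general point, by (M2) and Proposition \ref{prop-torelli}(1). The image is semisimple and graded, by (M1), so its summands of types $(-1,1)$ and $(1,-1)$ have equal dimensions. It thus contains $\so(T_k)^{1,-1}$ as well. These two subspaces generate $\so(T_k)$. Hence $\fh_T$ surjects onto each factor.

The factors are simple and $\fh_T$ is semisimple. If $\fh_T$ were a proper subalgebra, two of the projections would have the same kernel. By (M2), the corresponding maps $\phi_k$ and $\phi_l$ would have the same kernel at every point of $S_0$. This contradicts Proposition \ref{prop-torelli}(2).
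\end{proof}

\section{A product of curves dominating $Y$}\label{sec-curve}

In Section \ref{sec-prym} we realize a general $D$ as an Abel--Prym curve. In Section \ref{sec-B} we construct $B$ and prove that $m^*D$ is even. In Section \ref{sec-domination} we pass to cyclic covers.

\subsection{The nodal curve as an Abel--Prym curve}\label{sec-prym}
Let $C$ be a curve of genus $2$ and let $\xi\in\Pic^1(C)$ be general. Then $\xi$ is not effective, and $|2\xi|$ consists of one reduced divisor $p_1+p_2$, which is not invariant under the hyperelliptic involution. Set $M:=K_C+\xi$.

\begin{lem}\label{lem-pencil}
The system $|M|$ is a base point free pencil. Its member through $p_1$ is reduced and does not contain $p_2$.
\end{lem}

\begin{proof}
We have $h^0(M)=2$, and a base point $x$ would give $\xi\sim x$. If a member contains $p_1+p_2$, then $K_C-\xi$ is effective, and hence so is $\xi$. Suppose that the member through $p_1$ is $2x+y$. Then $2\xi-p_1$ is effective and equals $3x+2y-2K_C$ or $4x+y-2K_C$. Each of these conditions defines a proper closed subset of $C\times C$. So $M\sim2x+y$ lies in a subset of $\Pic^3(C)$ of dimension at most one, which a general $M$ avoids.
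\end{proof}

Let $\pi:C'\rightarrow C$ be the double cover defined by $\xi$ and branched at $p_1+p_2$, and let $\iota$ be its involution. The curve $C'$ has genus $4$. It is not hyperelliptic, since a hyperelliptic involution of $C'$ would descend to that of $C$ and preserve $p_1+p_2$. We have $K_{C'}=\pi^*M$, and the divisors of the anti-invariant holomorphic $1$-forms are the pullbacks of the members of $|M|$.

The kernel $P$ of $\Nm:\Pic^0(C')\rightarrow\Pic^0(C)$ is an abelian surface. The theta divisor $\Theta_{C'}$ restricts to twice a principal polarization $\Theta$ of $P$ \cite{mumford}, \cite[Theorem 12.3.3]{BL}. We identify $H^0(\Omega^1_P)$ with the space of anti-invariant forms on $C'$. Define
\[
\alpha:C'\rightarrow P,\qquad\alpha(y):=y-\iota y,
\]
and set $D:=\alpha(C')$. Note that $\alpha^*\omega=2\omega$ for $\omega\in H^0(\Omega^1_P)$.

\begin{lem}\label{lem-D}
The curve $D$ belongs to $|2\Theta|$, and its only singularity is an ordinary node at $0$. The pair $(P,D)$ at a general point of $S_0$ arises in this way.
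\end{lem}

\begin{proof}
The equality $\alpha(y)=\alpha(z)$ means that $y+\iota z\sim z+\iota y$. As $C'$ is not hyperelliptic, $\alpha$ is injective, except that it sends both ramification points to $0$. So $D$ has geometric genus $4$ and arithmetic genus at least $5$.

The number $\Theta_{C'}\cdot D$ is the trace of $(1-\iota)^2$ on $H^0(K_{C'})$, which is $8$. Thus $\Theta\cdot D=4$. The Hodge index theorem gives $D^2\leq8$, so the arithmetic genus is at most $5$. Equality holds throughout. Hence $D$ is numerically equivalent to $2\Theta$, and its only singularity is an ordinary node.

The divisor $D$ is symmetric and contains no non-zero $2$-torsion point. Its multiplicity at every $2$-torsion point is thus even. So $\OO(D)$ is totally symmetric and is isomorphic to $\OO(2\Theta)$ \cite[Sec.~4.7]{BL}.

The normalization of $D$, with the involution $-1$, recovers $(C',\iota)$. The pairs $(C,\xi)$ depend on five parameters, and the moduli space of pairs $(P,D)$ is irreducible of dimension five. The last statement follows.
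\end{proof}

\subsection{A curve whose translates are tangent to $D$}\label{sec-B}
Set
\[
P':=\{L\in\Pic^3(C')\ :\ \Nm L=M\},\qquad B:=\{L\in P'\ :\ h^0(L)>0\}.
\]
The surface $P'$ is a translate of $P$. For $L\in P'$ we have $L+\iota L=K_{C'}$. The involution $\iota$ preserves $B$.

\begin{lem}\label{lem-B}
The set $B$ is a smooth connected curve of class $2\Theta$ and genus $5$. Each $L\in B$ has a unique effective divisor $Z$. The tangent line of $B$ at $L$ is the kernel of the anti-invariant form $\omega_Z$ with divisor $Z+\iota Z$.
\end{lem}

\begin{proof}
Let $\hat B$ be the curve of effective divisors $Z$ on $C'$ with $\pi_*Z\in|M|$. It is finite and flat of degree $8$ over $|M|$. A point of $\hat B$ over a general member $x_1+x_2+x_3$ is a choice of a lift of each $x_i$. By Lemma \ref{lem-pencil}, the local monodromy around the member through $p_1$ exchanges the two lifts of one $x_i$ and fixes the other four lifts. The monodromy permutes the $x_i$ transitively, so it contains all three such exchanges. Hence $\hat B$ is irreducible.

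The map $\hat B\rightarrow P'$ has image $B$, and its fibers are complete linear systems. It is not constant, since $y\not\sim\iota y$ for general $y$. So its fibers are points, $B$ is an irreducible curve, and $h^0(L)=1$ for all $L\in B$.

By Riemann's theorem, the theta divisor of $\Pic^3(C')$ is smooth at $L$, and its conormal line is spanned by the form vanishing on $Z$. This form is $\omega_Z$, whose divisor is $\pi^*\pi_*Z$. It is anti-invariant, so it restricts non-trivially to $P'$. Thus $P'$ meets the theta divisor transversally along $B$, and all the statements follow.
\end{proof}

Define the surjective morphism
\[
m:B\times B\rightarrow P,\qquad m(L,L'):=L+L'-K_{C'}.
\]

\begin{prop}\label{prop-even}
Every component of the divisor $m^*D$ has multiplicity two.
\end{prop}

\begin{proof}
We have $m(\iota L,L')=L'-L$. So $m$ maps $\{\iota L\}\times B$ isomorphically onto the translate $B-L$. This translate is smooth, hence different from $D$. Every component of $m^*D$ therefore dominates the first factor. It suffices to show that $B-L$ meets $D$ everywhere with multiplicity two, for general $L\in B$.

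Let $Z=y_1+y_2+y_3$ be the divisor of $L$. The $y_i$ are distinct and are not ramification points. Set $Z_i:=Z-y_i+\iota y_i$. Then $Z_i$ defines a point of $B$, and $Z_i-Z=\alpha(\iota y_i)$. So $B-L$ meets $D$ at the four distinct points
\[
0,\quad\alpha(\iota y_1),\quad\alpha(\iota y_2),\quad\alpha(\iota y_3).
\]
The intersection multiplicity at $0$ is at least two, as $0$ is the node of $D$.

We have $Z_i+\iota Z_i=Z+\iota Z$. By Lemma \ref{lem-B}, the tangent line of $B-L$ at $\alpha(\iota y_i)$ is $\ker\omega_Z$. The form $\alpha^*\omega_Z=2\omega_Z$ vanishes at $\iota y_i$, so $\ker\omega_Z$ is also the tangent line of $D$ at that point. The three remaining multiplicities are thus at least two as well. The total intersection number is $(2\Theta)^2=8$. Hence all four multiplicities equal two, and there are no other points of intersection.
\end{proof}

\subsection{A cyclic cover of $B$}\label{sec-domination}
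By Proposition \ref{prop-even}, the character $m^*(\epsilon\chi)$ has trivial local monodromy, so it extends to $\pi_1(B\times B)$. The map $m$ is symmetric in its arguments. Hence
\begin{equation}\label{eq-psi}
m^*(\epsilon\chi)=\psi\boxtimes\psi
\end{equation}
for a character $\psi:\pi_1(B)\rightarrow\mu_N$. The square $\psi^2$ is the restriction of $\chi^2\neq1$, and $\pi_1(B)$ surjects onto $\pi_1(P)$ because $B$ is ample. So $\psi^k\neq1$ for every $k\in I$.

Let $\tilde B\rightarrow B$ be the \'etale $\mu_N$-cover defined by $\psi$; we allow it to be disconnected. Let $V$ be the faithful part of $H^1(\tilde B,\QQ)$. Its eigenspaces $V_k=H^1(B,\psi^k)$ have dimension $8$. Let $X$ be the isogeny factor of the Jacobian of $\tilde B$ with $H^1(X,\QQ)=V$. It has dimension $8f$ and is polarized by the cup product of $\tilde B$.

We have $m(\iota L,\iota L')=-m(L,L')$, and so $\iota^*\psi=\psi^{-1}$. Thus $\iota$ lifts to an automorphism $j$ of $\tilde B$ with $j\zeta=\zeta^{-1}j$ and $j^2=\pm1$. We get an action on $X$ of the quaternion algebra
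\[
\HH':=\QQ(\zeta)\oplus\QQ(\zeta)j.
\]
The Rosati involution inverts $\zeta$ and $j$, so it preserves $\HH'$ and fixes $F$. We will see in Lemma \ref{lem-Lambda} that $j^2=-1$, so that $\HH'=\HH$.

Equation (\ref{eq-psi}) lifts $m$ to a dominant rational map
\[
g:\tilde B\times\tilde B\dashrightarrow Y,
\]
which is equivariant for the multiplication $\mu_N\times\mu_N\rightarrow\mu_N$. All of the above can be carried out over the geometric generic point of $S_0$, by Lemma \ref{lem-D}. It thus spreads out over a smooth connected quasi-projective variety $S$ with an \'etale map $S\rightarrow S_0$. The image of $\pi_1(S)$ has finite index in $\pi_1(S_0)$, so Proposition \ref{prop-monodromy} holds over $S$. We shrink $S$ so that all the $\phi_k$ are isomorphisms everywhere, and so that the closures of the graphs of $g$ form a flat family.

\begin{lem}\label{lem-injective}
The closure of the graph of $g$ induces an injective map of local systems $g^*:T_k\rightarrow V_k\otimes V_k$.
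\end{lem}

\begin{proof}
By equivariance, the image lies in the $(k,k)$-eigenspace of $H^2(\tilde B\times\tilde B,\CC)$. This is $V_k\otimes V_k$, as $\psi^k\neq1$. The map is non-zero on $T_k^{2,0}$, since $g$ is dominant. The local system $T_k$ is irreducible, by Proposition \ref{prop-monodromy}.
\end{proof}

\section{Abelian $8f$-folds with spin monodromy}\label{sec-spin}

We recall some facts about $\so(7,\CC)$ \cite[Lecture 20]{FH}. Its non-trivial irreducible representations of dimension at most $8$ are the vector representation and the spin representation $\Delta$. The latter is self-dual, and $\Delta\otimes\Delta\cong\End(\Delta)$ has irreducible summands of dimensions $1$, $7$, $21$, and $35$. The seven-dimensional summand lies in $\wedge^2\Delta$. Its elements $\lambda$ act on $\Delta$ by Clifford multiplication, so that $\lambda^2$ is a scalar given by a non-degenerate quadratic form. The product of the elements of an orthogonal basis is a non-zero scalar. If $\lambda^2\neq0$, then the eigenspaces $W$ and $W'$ of $\lambda$ are four-dimensional, the stabilizer of $\lambda$ is $\so(\lambda^\perp)\cong\fsl(W)$, and $W'\cong W^*$.

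\subsection{The generic Hodge group}
Let $\fh$ be the monodromy algebra of $V$ over $S$.

\begin{prop}\label{prop-spin}
We have $\fh=\oplus_{k\in I/\pm1}\so(T_k)$, and $V_k$ is the spin representation of the factor $\so(T_k)$. The Lie algebra $\fg$ of the generic Hodge group of $V$ is $\QQ$-simple, and $\fg\otimes\CC=\fh$.
\end{prop}

\begin{proof}
The algebra $\fh$ surjects onto $\fh_T$, by Lemma \ref{lem-injective}. Let $\fs_k$ be the simple ideal of $\fh$ which maps isomorphically onto $\so(T_k)$. It acts non-trivially on $V_k$, by the same lemma. So $V_k$ is isomorphic to $\Delta$ or to $T_k\oplus\CC$.

Let $h$ be the operator which multiplies $V_k^{p,1-p}$ by $p$. By (M1) it induces a derivation of $\fs_k$, which is ${\rm ad}(x)$ for some $x\in\fs_k$. The eigenvalues of $x$ on $T_k$ are $1$, $0$, and $-1$. The difference $h-x$ commutes with $\fs_k$. If $V_k\cong T_k\oplus\CC$, then $h-x$ is a scalar on the first summand, and $h$ has three distinct eigenvalues. This is absurd, so $V_k\cong\Delta$. The other simple ideals of $\fh$ act on $V_k$ by scalars, hence trivially. As $\fh$ acts faithfully on $V\otimes\CC$, it is the sum of the $\fs_k$.

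We have
\begin{equation}\label{eq-End}
\End_{\HH'}(V)\otimes_\QQ\CC=\oplus_{k\in I/\pm1}\End(V_k).
\end{equation}
The centralizer of $\fh$ in this algebra is $F\otimes\CC$, on which the Rosati involution is trivial. The algebra $\fg\otimes\CC$ consists of Rosati-skew elements of (\ref{eq-End}) and contains $\fh$ as a semisimple ideal. So it equals $\fh$. Finally, ${\rm Aut}(\CC)$ permutes the $V_k$ transitively, and hence also the $\fs_k$. Thus $\fg$ is $\QQ$-simple.
\end{proof}

\subsection{A quadratic space of endomorphisms}\label{sec-Lambda}
The sum of the seven-dimensional irreducible $\fh$-submodules of (\ref{eq-End}) is stable under ${\rm Aut}(\CC)$. It is thus the complexification of a seven-dimensional $F$-subspace
\[
\Lambda\subset\End_{\HH'}(V).
\]
The formula $Q(\lambda):=\lambda^2$ defines a non-degenerate $F$-valued quadratic form on $\Lambda$, and $\fg=\so(\Lambda)$. Write $\Lambda\otimes_\QQ\RR=\oplus_\sigma\Lambda_\sigma$, where $\sigma$ runs over the real embeddings of $F$. If $F$ acts on $V_k$ through $\sigma$, then $\Lambda_\sigma\otimes\CC$ and $T_k$ are isomorphic representations of $\fg\otimes\CC$. So $\Lambda_\sigma$ is a variation of weight $0$ with Hodge numbers $(1,5,1)$, and the derivative of its period map is $\phi_k$.

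\begin{lem}\label{lem-Lambda}
\begin{enumerate}
\item The Rosati involution acts on $\Lambda$ by $-1$.
\item The form $Q$ has signature $(2,5)$ on each $\Lambda_\sigma$, and it is negative definite on the real vectors of type $(0,0)$.
\item The space $\Lambda$ is the orthogonal sum of two hyperbolic planes and a space $\Lambda_0$, which is isometric to the space of pure quaternions of $\HH'$ with the form $x\mapsto x^2$. Furthermore, $\HH'=\HH$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The involution is $F$-linear and commutes with the action of $\fh$, so it acts on each $\Lambda_\sigma$ by a sign. It fixes the product of an orthogonal basis, which is a scalar. Reversing the order of seven anticommuting factors changes the sign of their product. So the sign is $-1$.

(2) Let $J$ be the complex structure of $V\otimes\RR$. Positivity of the polarization and part (1) give $-{\rm tr}(\lambda J^{-1}\lambda J)>0$ for non-zero $\lambda\in\Lambda_\sigma$. Vectors of type $(0,0)$ commute with $J$, and those of type $(1,-1)+(-1,1)$ anticommute with it.

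(3) A quadratic form over $F$ of dimension at least $5$, which is indefinite at all real places, is isotropic. Applying this twice we split off two hyperbolic planes, with a totally negative definite complement $\Lambda_0$. The two planes generate a subalgebra $M_4(F)$ of the central simple algebra $\End_{\HH'}(V)$ of degree $8$. Its centralizer is a quaternion algebra with the Brauer class of $\HH'$, hence is isomorphic to $\HH'$.

Let $z$ be the product of an orthogonal basis of the two planes with squares $1,1,-1,-1$. Then $z^2=1$. For $\lambda\in\Lambda_0$, the element $\lambda z$ lies in the centralizer and has square $Q(\lambda)$. This square is a totally negative scalar when $\lambda\neq0$, so $\lambda z$ is a pure quaternion. We get the required isometry. It shows that $\HH'$ is totally definite, which forces $j^2=-1$.
\end{proof}

\subsection{An algebraic invariant tensor}
We identify $T_k$ with its image in $V_k\otimes V_k$. It is the seven-dimensional summand of $\wedge^2V_k$. Let $t_1,\dots,t_7$ be an orthonormal basis for the form (\ref{eq-form}), and set
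\[
\gamma_k:=\sum_{i=1}^7t_i\otimes t_i\in V_k^{\otimes4}.
\]

\begin{prop}\label{prop-cayley}
The tensor $\gamma_k$ is algebraic on $X_s^4$, for every $s\in S$ and every $k\in I$.
\end{prop}

\begin{proof}
The $(k,k)$-eigenspace of $\mu_N\times\mu_N$ in $H^4(Y\times Y,\CC)$ is $T_k\otimes T_k$, by Lemma \ref{lem-T}. The projection to this eigenspace of the class of the graph of $j_Y$ is algebraic. Up to sign it is the tensor dual to (\ref{eq-form}). Applying the correspondence $g^*\otimes g^*$ we find that $\gamma_k$ is algebraic on $\tilde B^4$. The projection $H^1(\tilde B,\QQ)\rightarrow H^1(X,\QQ)$ is induced by a divisor class on $\tilde B\times X$, by the Lefschetz $(1,1)$ theorem. Apply it to each of the four factors.
\end{proof}

\section{Weil classes from a Hodge vector in $\Lambda$}\label{sec-weil}

Let $K=F(\sqrt{-q})$, where $q\in F$ is totally positive.

\begin{lem}\label{lem-embedding}
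If $f$ is even, then $K$ embeds in $\HH$. If $f$ is odd, then $\QQ(\zeta)/F$ is ramified at exactly one finite prime $\mathfrak p$, and $K$ embeds in $\HH$ if and only if $\mathfrak p$ does not split in $K$.
\end{lem}

\begin{proof}
The extension $\QQ(\zeta)/F$ is ramified at no more than one finite prime \cite[Prop.~2.15]{washington}. At every other finite prime the unit $-1$ is a local norm, so $\HH$ is split there. The algebra $\HH$ is ramified at all $f$ real places, and its total number of ramified places is even. So it has no finite ramification if $f$ is even, and it is ramified at exactly one finite prime if $f$ is odd. A quadratic extension embeds in a quaternion algebra if and only if no ramified place splits in it.
\end{proof}

Assume from now on that $K$ embeds in $\HH$. Then $-q$ is the square of a pure quaternion, so it is represented by $\Lambda_0$. Let $\lambda\in\Lambda$ be any vector with $Q(\lambda)=-q$, and identify $K$ with $F(\lambda)$. The algebra $\HH\otimes_FK\cong M_2(K)$ acts on $V$. The Rosati involution preserves it and restricts to complex conjugation on $K$, by Lemma \ref{lem-Lambda}(1). So it is the adjoint involution of a hermitian form on $K^2$. Let $e\in M_2(K)$ be the orthogonal projection onto a non-isotropic line, and set
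\[
U:=eV.
\]
Then $\dim_KU=4$, and the polarization restricts to the trace of a non-degenerate skew-hermitian form on $U$.

\begin{lem}\label{lem-split}
The action on $U$ identifies the stabilizer $\so(\lambda^\perp)\subset\fg$ with $\su(U)$. The skew-hermitian space $U$ is split.
\end{lem}

\begin{proof}
The algebra $\so(\lambda^\perp)$ is semisimple, commutes with $M_2(K)$, and preserves the polarization. It acts faithfully on $U$, since $V\cong U\oplus U$. So it embeds in $\su(U)$, and both have dimension $15f$ over $\QQ$.

By Witt's theorem, an isometry of $\Lambda$ moves $\lambda$ into $\Lambda_0$. Hence $\lambda^\perp$ contains two orthogonal hyperbolic planes, and the $\QQ$-rank of $\so(\lambda^\perp)$ is at least $2$. The $\QQ$-rank of $\su(U)$ is the Witt index of $U$.
\end{proof}

\begin{prop}\label{prop-weil}
Assume that $\lambda$ is of type $(0,0)$ at a point $s\in S$. Then $U=H^1(A,\QQ)$ for an abelian $4f$-fold $A$ of split Weil type for $K$, and $X_s$ is isogenous to $A\times A$. For every embedding $\tau$ of $K$, the alternating tensors in $U_\tau^{\otimes4}$ are algebraic on $A^4$. In particular, $HW(A)$ consists of algebraic classes.
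\end{prop}

\begin{proof}
By assumption $M_2(K)$ is contained in $\End_\QQ(X_s)$. This gives $A$ and the isogeny. The Hodge numbers of $U_\tau$ are given by the signature of the form at $\tau$, which is $(2,2)$ by Lemma \ref{lem-split}.

Fix $\tau$, and choose $k\in I$ so that $F$ acts on $V_k$ through $\tau$. Let $W$ and $W'$ be the eigenspaces of $\lambda$ in $V_k$ with eigenvalues $\tau(\lambda)$ and $-\tau(\lambda)$. The projection $p:V\otimes\CC\rightarrow W$ onto this joint eigenspace of $\zeta$ and $\lambda$ belongs to $\End_\QQ(X_s)\otimes\CC$. So $p^{\otimes4}(\gamma_k)$ is algebraic, by Proposition \ref{prop-cayley}.

We claim that it is non-zero. As an $\fsl(W)$-module, $T_k$ is the orthogonal sum of a trivial line and an irreducible six-dimensional module $T'$. Consider the decomposition
\[
\wedge^2V_k=\wedge^2W\oplus(W\otimes W')\oplus\wedge^2W'.
\]
The middle term has irreducible summands of dimensions $1$ and $15$. So the trivial line lies in the middle term, and $T'\subset\wedge^2W\oplus\wedge^2W'$. A non-isotropic vector of $T'$ is a tensor of rank $8$, since Clifford multiplication by it is invertible. Thus $T'$ is not contained in $\wedge^2W'$, and $p^{\otimes2}$ maps it isomorphically onto $\wedge^2W$. It follows that $p^{\otimes4}(\gamma_k)$ is a non-zero $\fsl(W)$-invariant element of $W^{\otimes4}$. As $\dim W=4$, it spans the line of alternating tensors.

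Both $W$ and $U_\tau$ are images of rank one idempotents of the factor $M_2(K)\otimes_{K,\tau}\CC$ of $M_2(K)\otimes_\QQ\CC$. Some element of this factor therefore maps $W$ isomorphically onto $U_\tau$. Hence the alternating tensors in $U_\tau^{\otimes4}$ are algebraic. Their restrictions to the diagonal of $A^4$ span $\wedge^4U_\tau$.
\end{proof}

\section{Hodge generic Noether--Lefschetz loci}\label{sec-NL}

Assume in this section that $f\leq4$.

\subsection{Existence of Hodge vectors of a given square}
The following is a version of Green's density argument \cite[Prop.~5.20]{voisin}. See \cite{KU} for general results of this kind.

\begin{lem}\label{lem-NL}
Let $S^\circ\subset S$ be a non-empty simply connected analytic open subset. There exists $\lambda\in\Lambda$ with $Q(\lambda)=-q$, such that the locus in $S^\circ$ where $\lambda$ has type $(0,0)$ is smooth of dimension $5-f$ at some point.
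\end{lem}

\begin{proof}
Fix $s\in S^\circ$. Let $\omega_\sigma(t)$ be a holomorphic generator of $\Lambda_\sigma^{1,-1}$ near $s$, and denote the bilinear form of $Q$ by $\langle\ ,\ \rangle$. A real vector $\lambda=(\lambda_\sigma)$ has type $(0,0)$ at $t$ if and only if
\begin{equation}\label{eq-NL}
\langle\lambda_\sigma,\omega_\sigma(t)\rangle=0\quad\mbox{for all }\sigma.
\end{equation}
Each $\phi_k$ is an isomorphism at $s$. So for fixed $\sigma$, as $\lambda_\sigma$ ranges over the real vectors of type $(0,0)$ at $s$, the differentials of the functions $\langle\lambda_\sigma,\omega_\sigma(t)\rangle$ span the five-dimensional cotangent space over $\CC$. We can thus choose such vectors $\lambda^0_\sigma$, one place after another, so that the $f$ differentials are linearly independent. After rescaling we have $Q(\lambda^0_\sigma)=-\sigma(q)$, by Lemma \ref{lem-Lambda}(2).

The smooth affine quadric $Q=-q$ has an $F$-point. So it is rational and satisfies weak approximation. Choose an $F$-point $\lambda$ close to $(\lambda^0_\sigma)$, and apply the implicit function theorem to (\ref{eq-NL}).
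\end{proof}

\subsection{The Hodge group along the loci}
Recall that a \emph{special} subvariety is an irreducible component of a locus on which given rational tensors are Hodge. Special subvarieties are algebraic \cite{CDK}. We use the following case of the geometric Zilber--Pink theorem of Baldi, Klingler, and Ullmo.

\begin{thm}[{\cite[Theorem 3.1]{BKU}}]\label{thm-BKU}
Consider a polarizable integral variation of Hodge structure on a smooth connected quasi-projective variety $S$, with period map $\Phi$ and generic Mumford--Tate domain $\mathcal D$. Assume that the generic adjoint Mumford--Tate group is $\QQ$-simple. Then there is a proper Zariski closed subset $S'\subset S$ with the following property. If $Z\not\subset S'$ is a special subvariety with $\dim\Phi(Z)>0$, then its generic Mumford--Tate domain $\mathcal D_Z$ satisfies
\[
\dim\mathcal D-\dim\mathcal D_Z\leq\dim\Phi(S)-\dim\Phi(Z).
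\]
\end{thm}

Here $S'$ is the Zariski closure of the atypical Hodge locus of positive period dimension. By the cited theorem, each of its components is either atypical or has a decomposable adjoint Hodge datum. The variety $S$ itself is neither.

\begin{proof}[Proof of Theorem \ref{thm-main}]
The field $K$ embeds in $\HH$, by hypothesis or by Lemma \ref{lem-embedding}.

\underline{Step 1:} We construct one Hodge generic family. Theorem \ref{thm-BKU} applies to $V$, by Proposition \ref{prop-spin}. We have $\dim\mathcal D=5f$, and $\Phi$ is an immersion. Apply Lemma \ref{lem-NL} to an open subset disjoint from $S'$. We get a vector $\lambda$ and a special subvariety $Z\not\subset S'$ of dimension $5-f>0$ along which $\lambda$ is Hodge.

Let $\fg_Z$ be the Lie algebra of the generic Hodge group of $Z$. It is contained in $\so(\lambda^\perp)$, and Theorem \ref{thm-BKU} gives
\[
\dim\fg_Z^{-1,1}=\dim\mathcal D_Z\geq5f-f=\dim\so(\lambda^\perp)^{-1,1}.
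\]
So $\fg_Z\otimes\CC$ contains $\so(\lambda^\perp)^{-1,1}$ and its complex conjugate. These generate $\so(\lambda^\perp)\otimes\CC$, since $\lambda^\perp$ has signature $(2,4)$ at every real place. Hence $\fg_Z=\so(\lambda^\perp)=\su(U)$, by Lemma \ref{lem-split}.

Over a finite \'etale cover of a dense open subset of $Z$, the vector $\lambda$ is a rational endomorphism of the abelian scheme $X$. Proposition \ref{prop-weil} gives a family of abelian $4f$-folds $A$ of split Weil type over this cover, with algebraic Weil classes. Its very general member is Hodge generic. Its period map to $\Omega(U)$ is an immersion, as $X$ is isogenous to $A\times A$.

\underline{Step 2:} We prove density. All split skew-hermitian spaces of rank $4$ over $K$ are isometric, so $\M$ is an arithmetic quotient of $\Omega(U)$. After a further finite cover, the base of our family maps to $\M$ by a quasi-finite morphism. Its image contains a dense locally closed subvariety of dimension $5-f$. Translating the period map by an element of $SU(U)(F)$ replaces the family by an isogenous one. This preserves both Hodge genericity and the algebraicity of the Weil classes. By real approximation, $SU(U)(F)$ is dense in $SU(2,2)^f$, which acts transitively on $\Omega(U)$. So the union of the translates is dense in $\M$.

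\underline{Step 3:} We prove the Hodge conjecture for the powers of a Hodge generic member $A$. Its complexified Hodge group is the product of the groups $SL(U_\tau)$, one for each conjugate pair of embeddings, and $U_{\bar\tau}\cong U_\tau^*$. By the first fundamental theorem of invariant theory, the invariants in the tensor powers of $U\otimes\CC$ are spanned by permutations of tensor products of two kinds of tensors. These are the invariant tensors in $U_\tau\otimes U_{\bar\tau}$ and the alternating tensors in $U_\tau^{\otimes4}$. The former are algebraic by the Lefschetz $(1,1)$ theorem, and the latter by Proposition \ref{prop-weil}.

Pullback by the maps $A^n\rightarrow A^i$, whose coordinates are projections, gives a surjection from a direct sum of copies of $U^{\otimes i}$ onto $H^i(A^n,\QQ)$. It is surjective on invariants, as the Hodge group is reductive. So every Hodge class on $A^n$ is algebraic.
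\end{proof}

\section{Examples}\label{sec-examples}

\begin{example}
Take $N=8$ and $K=\QQ\big(\sqrt{-(n+\sqrt2)}\big)$, with $n\geq3$ odd. The norm $n^2-2$ is congruent to $7$ modulo $8$, so it is neither a square nor twice a square. Hence $K$ is not Galois over $\QQ$ and has no imaginary quadratic subfield. Theorem \ref{thm-main} gives three-dimensional families of abelian eightfolds, whose very general member has endomorphism algebra $K$ and carries a four-dimensional space of exceptional algebraic classes in $H^4$.
\end{example}

\begin{example}
Let $K=\QQ(\sqrt t,\sqrt{-q})$, where $t\in\{2,3,5\}$ and $q$ is any positive integer. Take $N=8$, $12$, or $10$ respectively. These are among the biquadratic fields for which secant sheaves are studied in \cite[Sec.~11.2.1]{markman-CM}. The eight-dimensional moduli spaces considered there are of split type. So each contains a dense union of Hodge generic threefolds along which the Weil classes are algebraic.
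\end{example}

\begin{example}
For $N=4$ or $6$ we have $F=\QQ$ and $\dim Z=4=\dim\M$. Algebraicity is preserved under specialization. So the Weil classes are algebraic on all split abelian fourfolds, for every imaginary quadratic field in which $2$ or $3$ does not split. This is a special case of the theorem of \cite{markman-kummers}, obtained here without hyper-K\"ahler geometry.
\end{example}

\begin{rem}
The bound on $f$ is used only in Section \ref{sec-NL}. For $f=5$ the proof of Lemma \ref{lem-NL} produces isolated points with algebraic Weil classes, but Theorem \ref{thm-BKU} does not determine their Hodge groups. For $f>5$ the equations (\ref{eq-NL}) outnumber the parameters.
\end{rem}

\end{document}
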